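\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newcommand\G{\mathcal G}
\newcommand\F{\mathcal F}
\newcommand\J{\mathcal J}
\newcommand\Ss{\mathcal S}
\newcommand\one{\mathbf 1}
\DeclareMathOperator{\dist}{dist}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\title{Lattice trees and animals on nonamenable graphs:\\
mean-field exponents and open questions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study lattice trees and lattice animals on nonamenable unimodular transitive graphs, a class that contains every Cayley graph of every finitely generated nonamenable group. We prove that the critical two-point function is a bounded operator on $\ell^2$, so that the square diagram converges, and that the exponents of the susceptibility and of the mean distance both equal $1/2$. No further assumption on the geometry or on the generating set is needed. The main tool is a surgery that connects several copies of one object through a junction.
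\end{abstract}

\section{Introduction}

Lattice trees and lattice animals are the standard discrete models of branched polymers, and counting them is a classical problem in combinatorics and statistical mechanics. Their number grows exponentially with their size, at a rate that depends on the details of the graph, while the corrections to this growth are described by critical exponents that should be universal. On Euclidean lattices the exponents are predicted to take their mean-field values above dimension eight \cite{LI}. The bound $\gamma\ge 1/2$ for the susceptibility exponent goes back to \cite{BFG,TH}. Tasaki and Hara \cite{TH} showed that equality follows from the convergence of the \emph{square diagram}, and Hara and Slade \cite{HS1} verified this condition by the lace expansion, in very high dimension and for sufficiently spread-out models above dimension eight (see also \cite{HS2}).

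Nonamenable graphs are infinite-dimensional at large scales, so mean-field behaviour is expected on all of them. In general, however, they offer no small parameter in which to expand. For percolation, the expectation was confirmed under additional hypotheses such as large girth \cite{NP} or hyperbolicity \cite{H1}, and very recently in full generality \cite{OAI}. For the self-avoiding walk, see \cite{NP,H2,LLP}. Much less is known about branched polymers. The closest result is due to Madras and Wu \cite{MW}, who obtained mean-field exponents on lattices arising from regular tessellations of two- and three-dimensional hyperbolic space. To our knowledge the general case has remained open, even for arbitrary Cayley graphs of hyperbolic groups or of $F_2\times\mathbb Z$. It is not a consequence of the results on percolation, which rely on a product measure and on its correlation inequalities.

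In this paper we settle the problem for all nonamenable Cayley graphs. More generally, let $\G=(V,E)$ be a connected simple graph of finite degree $d$, with a root $o$ and a transitive group of automorphisms $\Gamma$. We make two assumptions. The first is \emph{unimodularity}, that is, the mass-transport principle
\begin{equation}\label{mtp}
\sum_y K(o,y)=\sum_x K(x,o)
\end{equation}
for every $\Gamma$-invariant $K:V\times V\to[0,\infty]$. It holds on every Cayley graph. The second is \emph{nonamenability}, which is equivalent to a Poincar\'e inequality on $\G$, and also to
\begin{equation}\label{gap}
\rho:=\|P\|_{\ell^2\to\ell^2}<1,
\end{equation}
where $P$ is the transition matrix of simple random walk (see \cite[Chapters 6 and 8]{LP}).

A \emph{lattice animal} is a finite connected subgraph of $\G$, possibly a single vertex, and a \emph{lattice tree} is an animal without cycles. We fix either class once and for all, and call its elements \emph{polymers}. The size $|A|$ of a polymer is its number of edges, and $v(A)$ is its number of vertices. If $t_n$ is the number of polymers of size $n$ that contain $o$, we set
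\[
\lambda:=\limsup_{n}t_n^{1/n}\in[1,d^2],\qquad z_c:=1/\lambda .
\]
The two-point function, the susceptibility and the mean distance are
\begin{gather*}
G_z(x,y):=\sum_{A\ni x,y}z^{|A|},\qquad \chi(z):=\sum_yG_z(o,y),\\
\xi(z):=\frac1{\chi(z)}\sum_y\dist(o,y)\,G_z(o,y).
\end{gather*}
Writing $\asymp$ for equality up to positive multiplicative constants, our main result reads as follows.

\begin{theorem}[critical exponents]\label{THM1}
For lattice trees and for lattice animals on $\G$,
\begin{equation}\label{exps}
\chi(z)\asymp(z_c-z)^{-1/2},\qquad \xi(z)\asymp(z_c-z)^{-1/2}
\qquad\forall z\in[z_c/2,z_c),
\end{equation}
and
\begin{equation}\label{tail}
\sum_{j\ge n}t_j\lambda^{-j}\asymp n^{-1/2}\qquad\forall n\ge1.
\end{equation}
\end{theorem}

Thus $\gamma=\nu=1/2$, as on a regular tree, and \eqref{tail} is the summed form of the law $t_n\asymp n^{-3/2}\lambda^n$. Behind these estimates lies a property of the critical point itself.

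\begin{theorem}[critical two-point function]\label{THM2}
The kernel $G_{z_c}$ is a bounded operator on $\ell^2(V)$. In particular, the square diagram $G_{z_c}^4(o,o)$ is finite. Moreover, there are $c,C>0$ such that
\[
G_{z_c}(x,y)\le Ce^{-c\dist(x,y)}\qquad\forall x,y\in V.
\]
\end{theorem}

Even the finiteness of the single entry $G_{z_c}(o,o)=\sum_nt_n\lambda^{-n}$ requires a proof, since it is expected to fail on low-dimensional Euclidean lattices.

\begin{remark}
We do not prove the pointwise estimate $t_n\asymp n^{-3/2}\lambda^n$, although we believe that it holds. Our proof also leaves open the case of nonunimodular graphs, since it uses \eqref{mtp} at several points.
\end{remark}

Our method resembles the argument by which Dovetta, Serra and Tilli \cite{DST} obtained a Poincar\'e inequality with remainder on the binary metric tree. They cut a function at one point, duplicate the pieces, and attach the copies to a compact junction. The result is admissible in the sharp inequality from which they started, and the contribution of the junction is left over as a remainder. Here the sharp constant is $\lambda$, and the admissible objects are polymers. On a general graph the copies do not fit together exactly, but by \eqref{gap} they are likely to be disjoint if the junction is made of sufficiently long random walks. To state the outcome, let $\dist_A$ be the graph distance within $A$, and define
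\begin{gather*}
N(z):=\|G_z\|_{\ell^2\to\ell^2},\qquad
\chi_3(z):=\sum_{A\ni o}v(A)^2z^{|A|},\\
\psi(z):=\sum_y\sum_{A\ni o,y}\dist_A(o,y)\,z^{|A|}.
\end{gather*}

\begin{theorem}[junction inequalities]\label{THM3}
There are $c,\alpha>0$ such that, for every $z\in[z_c/2,z_c)$,
\begin{equation}\label{junction}
\chi_3\ge c\,\Lambda^{-\alpha}\chi^3,\qquad
\psi\ge c\,\Lambda^{-\alpha}\chi^2,
\qquad\text{where }\Lambda:=\min\{N^2,\chi_3/\chi\}.
\end{equation}
\end{theorem}

These inequalities imply that the critical weight of the polymers of size at most $n$ grows at most polynomially in $n$. They also yield a dichotomy: either $G_{z_c}$ is bounded, or the norms of its truncations grow at least polynomially. To exclude the second case we repeat the surgery, this time duplicating the junctions themselves. Copies of a given junction, connected through much larger polymers, form a new junction whose cost is lower by a fixed amount on a logarithmic scale. After finitely many rounds the cost becomes negative, which violates the polynomial upper bound.

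Some of the tools are borrowed. The first inequality in \eqref{junction} is a nonperturbative version of the one in \cite{TH}, and tree-graph bounds originate in \cite{AN}. The use of random walk estimates to separate clusters, and of differential inequalities for $\ell^2$ norms, is familiar from \cite{NP,H1}. The proof in \cite{OAI} also constructs kernels whose norm decays much faster than their cost, and Proposition~\ref{amplify} is akin to that step. The construction there exchanges pieces of independent percolation configurations, and none of its results is used here.

\medskip
Section~\ref{sec2} contains the proof of Theorem~\ref{THM3} and the resulting a priori estimates. In Section~\ref{sec3} we iterate the surgery and prove Theorem~\ref{THM2}. Theorem~\ref{THM1} is deduced in Section~\ref{sec4}.

\medskip
\noindent{\bf Notation}. All kernels are nonnegative, products of kernels are matrix products, and $\|K\|\in[0,\infty]$ is the operator norm on $\ell^2(V)$. This norm is monotone in $K$ and dominates every entry. If $K$ is invariant, then \eqref{mtp} and the Schur test give
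\begin{equation}\label{schur}
\|K\|\le w(K):=\sum_yK(o,y).
\end{equation}
We often bound by $d^{k+1}$ both the volume of a ball of radius $k$ and the number of paths of length at most $k$ from a given vertex. The positive constants $c,C$ depend only on $\G$ and on the class of polymers.

\section{Inequalities and a priori estimates}\label{sec2}

We begin with a splitting property. If $\gamma_1,\dots,\gamma_r$ are edge-disjoint paths in a polymer $A$, possibly of length zero, then $A$ is an edge-disjoint union of polymers $A_i\supset\gamma_i$. Indeed, the remaining edges can be assigned, one at a time, to a part that they touch.

Let $G_z(x,y,u)$ be the sum of $z^{|A|}$ over the polymers that contain $x,y,u$. In such a polymer there are three edge-disjoint paths from some vertex $p$ to $x$, $y$ and $u$, so that
\begin{equation}\label{treegraph}
G_z(x,y,u)\le\sum_pG_z(x,p)\,G_z(p,y)\,G_z(p,u).
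\end{equation}
The same bound holds if all polymers are restricted to have size at most $n$. Similarly, cutting a fixed shortest path from $x$ to $y$ in $A$ at $j$ distinct vertices gives
\begin{equation}\label{cutpath}
\sum_{A\ni x,y}\binom{\dist_A(x,y)+1}{j}z^{|A|}\le G_z^{\,j+1}(x,y).
\end{equation}

\begin{proof}[{\bf Proof of Theorem \ref{THM3}}]
Let $q\in\{2,3\}$ and $k\ge1$. Run $q$ independent simple random walks of $k$ steps from $o$, which we call legs, and let $x_1,\dots,x_q$ be their endpoints. Given the legs, choose independently $q$ pairs $(A_i,y_i)$ with $x_i,y_i\in A_i$, each with probability $z^{|A_i|}/\chi$. Given $x_i$, the polymer $A_i$ contains a vertex $u$ with probability $D(x_i,u)$, where
\[
D(x,u):=\frac1\chi\sum_yG_z(x,y,u).
\]
We have $w(D)=\chi_3/\chi$, and $D\le G_z^2$ by \eqref{treegraph}. Hence $\|D\|\le\Lambda$. Note also that $\Lambda\ge1$.

For $i\ne j$, the expected number of common vertices of $A_i$ and $A_j$ is
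\[
\sum_u\big(P^kD\big)(o,u)^2\le\rho^{2k}\Lambda^2,
\]
and the expected number of visits of the $j$-th leg to $A_i$ is
\[
\sum_{t=0}^k\sum_uP^t(o,u)\,\big(P^kD\big)(o,u)\le\frac{\rho^k\Lambda}{1-\rho}.
\]
Let $k$ be the least integer such that $\rho^k\Lambda\le(1-\rho)/24$. Then, with probability at least $1/2$, the $A_i$ are pairwise disjoint and no leg meets the polymer of another leg. In particular, $o$ then lies in none of the $A_i$.

On this event, stop the $i$-th leg at its first vertex $\hat x_i$ in $A_i$. The union of the stopped legs is connected, and it meets $A_i$ only at $\hat x_i$, where it has degree one. Let $J$ be a minimal subtree of this union containing all the $\hat x_i$. It is a path if $q=2$ and a tripod if $q=3$, and its leaves are the $\hat x_i$. Therefore
\[
A:=J\cup A_1\cup\dots\cup A_q
\]
is a polymer, and $|A|\le qk+\sum_i|A_i|$. The data $(A,y_1,\dots,y_q,J)$ determine the pairs $(A_i,y_i)$, so each value of these data has probability at most $\chi^{-q}z^{|A|-qk}$.

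We now count the possible junctions $J$, given $(A,y_1,\dots,y_q)$. If $q=3$, the branch vertex of $J$ is the only vertex that lies on every path of $A$ joining two of the $y_i$. Thus $J$ is determined by the lengths of its three arms, and there are at most $(3k)^3$ choices. If $q=2$, then $J$ is determined by its length and by its first edge, which separates $y_1$ from $y_2$. This leaves at most $2k\dist_A(y_1,y_2)$ choices.

Finally we sum over the data, and use \eqref{mtp} to move the root from the origin of the legs to $y_1$. Given $J$, the origin of the legs has at most $d^{k+1}$ possible positions. We obtain
\[
\frac12\le\chi^{-3}z^{-3k}d^{k+1}(3k)^3\chi_3,\qquad
\frac12\le\chi^{-2}z^{-2k}d^{k+1}\,2k\,\psi .
\]
Since $z\ge z_c/2$ and $k\le C+\log\Lambda/\log(1/\rho)$, this proves \eqref{junction}.
\end{proof}

Since $2|A|/d\le v(A)\le|A|+1$ and $\chi'\ge2d$, we have
\begin{equation}\label{deriv}
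\chi'(z)\asymp\chi_3(z)\qquad\forall z\in[z_c/2,z_c),
\end{equation}
so the first bound in \eqref{junction} is a differential inequality. For real $n\ge2$, let $G_{\le n}$ denote the part of $G_{z_c}$ that comes from polymers of size at most $n$.

\begin{lemma}[a priori estimates]\label{apriori}
For every $z\in[z_c/2,z_c)$,
\begin{equation}\label{chibounds}
c\,(z_c-z)^{-1/2}\le\chi(z)\le C\,(z_c-z)^{-(1+\alpha)/2}.
\end{equation}
Moreover, there is $\beta>0$ such that
\begin{equation}\label{poly}
w(G_{\le n})\le n^\beta\qquad\forall n\ge2 .
\end{equation}
\end{lemma}

\begin{proof}
Let $\chi^{(n)}(z)$ be the susceptibility restricted to polymers of size at most $n$. The truncated form of \eqref{treegraph} gives $(\chi^{(n)})'\le C(\chi^{(n)})^3$ on $[z_c/2,\infty)$, whence
\[
\chi^{(n)}(z)^{-2}\le\chi^{(n)}(z')^{-2}+C(z'-z)\qquad\forall z'>z_c .
\]
Letting $n\to\infty$ and then $z'\downarrow z_c$, we obtain the lower bound in \eqref{chibounds}.

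Using $\Lambda\le\chi_3/\chi$ in \eqref{junction}, and recalling \eqref{deriv}, we find $\chi'\ge c\,\chi^{1+2/(1+\alpha)}$. Integration from $z$ to $z_c$ gives the upper bound. Finally, \eqref{poly} follows from $w(G_{\le n})\le4\chi\big(z_c(1-1/n)\big)$.
\end{proof}

\begin{lemma}[dichotomy]\label{dichotomy}
Either $\|G_{z_c}\|<\infty$, or there is $\delta>0$ such that $\|G_{\le n}\|\ge n^\delta$ for all large $n$.
\end{lemma}

\begin{proof}
Assume $\|G_{z_c}\|=\infty$, so that $N(z)\to\infty$ as $z\uparrow z_c$ by monotone convergence. For $z\in[z_c/2,z_c)$, \eqref{treegraph} gives
\[
\partial_zG_z(x,y)\le\frac d{2z}\sum_uG_z(x,y,u)\le C\chi\,G_z^2(x,y).
\]
Since $N\le\chi$, the function $N$ is locally Lipschitz, and $N'\le C\chi N^2$ almost everywhere. On the other hand, $\chi'\ge c\chi^3N^{-2\alpha}$ by \eqref{junction} and \eqref{deriv}. Therefore
\[
-\big(N^{-1-2\alpha}\big)'\le C\chi N^{-2\alpha}\le C\chi'/\chi^2 .
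\]
Integrating up to $z_c$ and using \eqref{chibounds}, we obtain
\[
N(z)^{-1-2\alpha}\le C/\chi(z)\le C(z_c-z)^{1/2}.
\]
Now take $z=z_c(1-n^{-1/2})$. By \eqref{schur} and \eqref{poly},
\[
c\,n^{1/(4+8\alpha)}\le N(z)\le\|G_{\le n}\|+\sum_{j>n}j^\beta e^{-j/\sqrt n}.
\]
The last sum tends to zero, so any $\delta\in(0,1/(4+8\alpha))$ will do.
\end{proof}

\section{Boundedness of the critical two-point function}\label{sec3}

In this section we assume that the second alternative of Lemma~\ref{dichotomy} holds, and we derive a contradiction.

A \emph{segment} is a triple $(A,x,y)$, where $A$ is a polymer and $x,y\in A$. We call $x$ its start and $y$ its end. A \emph{family} is a $\Gamma$-invariant set $\F$ of segments of bounded size. Its kernel, weight and norm are
\[
K_\F(x,y):=\sum_{(A,x,y)\in\F}z_c^{|A|},\qquad
w(\F):=w(K_\F),\qquad\|\F\|:=\|K_\F\|.
\]
To \emph{sample} from a nonempty family $\F$ at $x$ means to choose $(A,x,y)\in\F$ with probability $z_c^{|A|}/w(\F)$. A \emph{link} is a simple random walk of $k$ steps.

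A \emph{chain} is a sequence of random parts $Z_1,Z_2,\dots$, each of which is a link or a sample from a family. Each part starts at the end of the previous one and is otherwise independent of the past. The transition kernel $Q_i$ from the start to the end of $Z_i$ is either $P^k$ or $K_\F/w(\F)$. In both cases $\|Q_i\|\le1$, by \eqref{schur}.

\begin{lemma}\label{meet}
If each $Z_i$ has at most $n_i$ vertices, then for $i<j$
\[
\mathbb P(Z_i\cap Z_j\ne\emptyset)\le n_in_j\prod_{i<h<j}\|Q_h\|.
\]
\end{lemma}

\begin{proof}
Let $F(x,u)$ be the probability that $Z_j$ contains $u$ when it starts at $x$. Then $\|F\|\le n_j$ by \eqref{schur}. Given $Z_i$, with end $y$, each of its vertices $u$ lies in $Z_j$ with probability $(Q_{i+1}\cdots Q_{j-1}F)(y,u)$. This entry is at most the product of the norms.
\end{proof}

We now fix some constants. For $m\ge2$ let $k(m):=\lceil3\log m/\log(1/\rho)\rceil$, so that $\rho^{k(m)}\le m^{-3}$. Choose $b>0$ such that
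\begin{equation}\label{defb}
2(m+1)^2d^{\,6k(m)+6}\lambda^{2k(m)}\le m^{b/2}\qquad\forall m\ge2 .
\end{equation}
Then set
\[
\kappa:=2b+3\beta+3,\qquad a_0:=1+\frac{2\kappa\log\lambda}{\log(1/\rho)},
\]
and fix an integer
\begin{equation}\label{defM}
M>\max\big\{2,\ 2\beta,\ 4(a_0+b)/\delta\big\}.
\end{equation}
For real numbers $\ell>1$ and $a$, an \emph{$(\ell,a)$-junction} is a family $\J$ of segments of size at most $\ell^{2/M}$ such that
\begin{equation}\label{defjunction}
\|\J\|\le\ell^{-\kappa}w(\J),\qquad w(\J)\ge\ell^{-a}.
\end{equation}
By Lemma~\ref{meet}, the first condition allows $\J$ to keep polymers of size $\ell$ apart. The exponent $a$ measures the cost of doing so. Below, the threshold implicit in ``$\ell$ large'' never depends on $\J$.

\begin{lemma}\label{base}
If $\ell$ is large, there exists an $(\ell,a_0)$-junction.
\end{lemma}

\begin{proof}
Let $n=\lceil2\kappa\log\ell/\log(1/\rho)\rceil$. For a self-avoiding path $\gamma$, let $\pi(\gamma)$ be the probability that $\gamma$ is the loop erasure of a simple random walk of $n$ steps with the same starting point. When it is positive, $\pi(\gamma)z_c^{-|\gamma|}$ lies in $[d^{-n},\lambda^n]$, which is covered by at most $Cn$ intervals of the form $[s,2s)$. For one of these intervals, the corresponding paths from $o$ have total probability at least $1/(Cn)$.

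All the paths corresponding to this interval form a family $\J$ with $sK_\J\le P^n$ and $2s\,w(\J)\ge1/(Cn)$. Hence $\|\J\|\le2Cn\rho^nw(\J)$, and $w(\J)\ge z_c^n$ because $\J$ is not empty. For large $\ell$ these bounds imply \eqref{defjunction} with $a=a_0$, and moreover $n\le\ell^{2/M}$.
\end{proof}

Now let $\J$ be an $(\ell,a)$-junction with $\ell$ large, and put
\[
m:=\ell^{2/M},\qquad k:=k(m),
\]
so that $2k\le m\le\ell$. The large segments that we shall place between copies of $\J$ need two properties.

The first keeps them away from the neighbouring copies. Let $F^+(x,u)$ be the sum of $z_c^{|A|}/w(\J)$ over the segments of $\J$ that start at $x$ and contain $u$. Define $F^-(x,u)$ in the same way, with segments that end at $x$. Both kernels have row sums at most $m+1$, the second one by \eqref{mtp}. Hence
\[
H:=P^k(F^++F^-)\qquad\text{satisfies}\qquad\|H\|\le2(m+1)\rho^k\le4m^{-2}.
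\]
A segment $(A,x,y)$ is \emph{sparse} if $H\one_A(x)\le1/m$ and $H\one_A(y)\le1/m$, where $\one_A$ is the indicator of the vertex set of $A$.

The second property allows us to locate the copies after the surgery. A segment $(A^*,x^*,y^*)$ is an \emph{extension} of $(A,x,y)$ if $\dist(x,x^*)\le k$, $\dist(y,y^*)\le k$ and
\[
A^*=A\cup\gamma\cup\gamma',
\]
where $\gamma,\gamma'$ are paths of length at most $k$ that start at $x^*,y^*$ and share no edge with $A$. Given the extension, there are at most $d^{2k+2}$ choices for $(x,y)$, and then at most $d^{2k+2}$ choices for $A$.

We call $(A^*,x^*,y^*)$ \emph{reducible} if $A^*$ is the edge-disjoint union of three polymers
\[
A_1\ni x^*,u,\qquad A'\ni u,u',\qquad A_2\ni u',y^*,
\]
where $(A',x',y')\in\J$ for some $x',y'$ with $\dist(u,x')\le k$ and $\dist(u',y')\le k$. A segment is \emph{primitive} if none of its extensions is reducible.

\begin{lemma}\label{pieces}
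Let $\Ss$ be the family of sparse primitive segments of size at most $\ell$. If $\ell$ is large, then $w(\Ss)\ge\ell^{\delta/2}$.
\end{lemma}

\begin{proof}
The indicator of the condition $H\one_A(x)>1/m$ is at most $mH\one_A(x)$. Hence the segments of size at most $\ell$ that are not sparse have a kernel bounded by
\[
m\big(HG_{\le\ell}+G_{\le\ell}H^{T}\big),
\]
whose norm is at most $8\|G_{\le\ell}\|/m$.

Next, let $B(x,y)$ be the indicator of $\dist(x,y)\le k$. Summing over reducible extensions, we see that the segments of size at most $\ell$ that are not primitive have a kernel bounded by
\[
d^{2k+2}\lambda^{2k}\,B\,G_{\le2\ell}\,B\,K_\J\,B\,G_{\le2\ell}\,B .
\]
Here $\|B\|\le d^{k+1}$, while $\|\J\|\le\ell^{\beta-\kappa}$ by \eqref{defjunction} and \eqref{poly}. By \eqref{defb} and \eqref{poly}, the norm of this kernel is at most $\ell^b(2\ell)^{2\beta}\ell^{\beta-\kappa}$, which is less than $1$ for large $\ell$. Therefore
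\[
w(\Ss)\ge\|\Ss\|\ge(1-8/m)\|G_{\le\ell}\|-1,
\]
and the claim follows from $\|G_{\le\ell}\|\ge\ell^\delta$.
\end{proof}

We can now carry out the main surgery.

\begin{proposition}\label{amplify}
Let $a\le a_0$ and let $\ell$ be large. If there exists an $(\ell,a)$-junction, then there exists an $(\ell^M,a-\delta/4)$-junction.
\end{proposition}

\begin{proof}
With $\J$ and $\Ss$ as above, consider the chain
\[
J_0,\ L_1,\ S_1,\ L_1',\ J_1,\ L_2,\ S_2,\ L_2',\ J_2,\ \dots,\ S_M,\ L_M',\ J_M
\]
started at $o$. The $J_j$ are sampled from $\J$, the $S_j$ are sampled from $\Ss$, and $L_j,L_j'$ are links. We call the chain \emph{good} if two of its parts intersect only when they are consecutive, or when they are $L_j$ and $L_j'$ for the same $j$. The proof is divided into four parts.

\medskip
\noindent{\em Part 1: the chain is good with probability at least $1/2$.}
There are three kinds of forbidden pairs.

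If some $J_j$ lies strictly between two parts, then by Lemma~\ref{meet} they intersect with probability at most $(2\ell)^2\ell^{-\kappa}$.

In each of the pairs $(J_{j-1},L_j')$, $(J_{j-1},J_j)$ and $(L_j,J_j)$, the two parts have at most $m+1$ vertices and a link lies between them. By the same lemma, they intersect with probability at most $(m+1)^2\rho^k\le4/m$.

The remaining pairs are $(S_j,J_j)$ and $(J_{j-1},S_j)$. Write $S_j=(A,x,y)$. The expected number of common vertices of the first pair is $\mathbb E[P^kF^+\one_A(y)]$. For the second pair it is $\mathbb E[P^kF^-\one_A(x)]$, as one sees by using \eqref{mtp} to move the root from the start of $J_{j-1}$ to the start of $S_j$. Both are at most $1/m$, because $S_j$ is sparse.

Since $M$ is fixed, the sum of these bounds over all forbidden pairs tends to zero as $\ell\to\infty$.

\medskip
\noindent{\em Part 2: the surgery.}
Consider a good chain. Let $u_j$ be the last vertex of $L_j$ in $J_{j-1}$. Follow $L_j$ from this last visit until it next meets $S_j$, and let $\gamma_j$ be the loop erasure of this walk. Let $u_j'$ be the first vertex of $L_j'$ in $J_j$. Follow $L_j'$ backwards from this first visit until it meets $S_j\cup\gamma_j$, and let $\gamma_j'$ be the loop erasure of this walk.

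Since the chain is good, both paths have at least one edge, and
\[
S_j^*:=S_j\cup\gamma_j\cup\gamma_j'
\]
is a polymer in which $u_j$ and $u_j'$ have degree one. With start $u_j$ and end $u_j'$, it is an extension of $S_j$. In the sequence $J_0,S_1^*,J_1,\dots,S_M^*,J_M$, consecutive polymers share exactly one vertex, and all other pairs are disjoint. Their union $A$ is therefore a polymer.

The \emph{output} of the chain is the segment formed by $A$, the start of $J_0$ and the end of $J_M$. Let $\J'$ be the family of the outputs of all good chains, started at arbitrary vertices. For large $\ell$ their size is at most
\[
(M+1)m+M(\ell+2k)\le\ell^2=(\ell^M)^{2/M}.
\]
A chain determines its output, and $|A|$ is at least the total size of the $J_j$ and the $S_j$. Since $d^kP^k$ counts the possible links,
\[
K_{\J'}\le K_\J\big(d^{2k}P^kK_\Ss P^kK_\J\big)^M .
\]
By \eqref{schur} and \eqref{defb}, and since $m^{bM/2}=\ell^b$, this gives
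\begin{equation}\label{newnorm}
\|\J'\|\le\ell^b\,\|\J\|^{M+1}w(\Ss)^M .
\end{equation}

\medskip
\noindent{\em Part 3: recovering the chain from its output.}
Fix an output, and list the edges that separate its start from its end, in their natural order. For any good chain with this output, let $e_j$ and $e_j'$ be the edges of $S_j^*$ at $u_j$ and $u_j'$. Then $e_1,e_1',\dots,e_M,e_M'$ appear in the list in this order, and they determine the polymers $J_j$ and the segments $S_j^*$. We claim that this sequence has at most $(m+1)^{2M}$ possible values.

The listed edges before $e_1$ belong to $J_0$, those between $e_j'$ and $e_{j+1}$ belong to $J_j$, and those after $e_M'$ belong to $J_M$. Hence there are at most $m+1$ choices for $e_1$, for $e_{j+1}$ given $e_j'$, and for $e_M'$.

It remains to choose $e_j'$ given $e_j$, when $j<M$. Among the good chains with this output and this $e_j$, take one for which $e_j'$ comes earliest. Take any other such chain, and mark its data with a tilde. Suppose that $\tilde e_j'$ equals $e_{j+1}$ or comes after it. Then $\tilde S_j^*$ is the edge-disjoint union of $S_j^*$, of $J_j$, and of a polymer containing $u_{j+1}$ and $\tilde u_j'$. Since $u_j'$ and $u_{j+1}$ are within distance $k$ of the start and of the end of $J_j$, respectively, the segment $\tilde S_j^*$ is reducible. This is impossible, because $\tilde S_j$ is primitive. Thus $\tilde e_j'$ is either $e_j'$ or one of the at most $m$ listed edges of $J_j$, and the claim follows.

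Given the sequence, each segment $S_j$ has at most $d^{4k+4}$ possible values. The end of $J_{j-1}$ and the start of $J_j$ together have at most $d^{2k+2}$. So an output arises from at most $\big[(m+1)^2d^{6k+6}\big]^M$ lists of segments $(J_0,S_1,\dots,S_M,J_M)$.

\medskip
\noindent{\em Part 4: conclusion.}
The paths $\gamma_j,\gamma_j'$ have at most $2kM$ edges in total. Hence each list of segments that can produce an output with polymer $A$ has probability at most
\[
\frac{\lambda^{2kM}z_c^{|A|}}{w(\J)^{M+1}w(\Ss)^M}.
\]
Summing over the outputs that start at $o$, and using Part~1, Part~3 and \eqref{defb}, we find
\begin{equation}\label{newweight}
w(\J')\ge\ell^{-b}\,w(\J)^{M+1}w(\Ss)^M .
\end{equation}
Since $\kappa\ge2b$, the bounds \eqref{newnorm}, \eqref{newweight} and \eqref{defjunction} give
\[
\|\J'\|\le\ell^{2b-\kappa(M+1)}w(\J')\le(\ell^M)^{-\kappa}w(\J').
\]
Moreover, by \eqref{newweight}, Lemma~\ref{pieces} and \eqref{defM},
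\[
w(\J')\ge\ell^{-b-a(M+1)+\delta M/2}\ge(\ell^M)^{-(a-\delta/4)} .
\]
Thus $\J'$ is an $(\ell^M,a-\delta/4)$-junction.
\end{proof}

\begin{proof}[{\bf Proof of Theorem \ref{THM2}}]
Suppose that $\|G_{z_c}\|=\infty$, so that the second alternative of Lemma~\ref{dichotomy} holds. Start from Lemma~\ref{base} and apply Proposition~\ref{amplify} $\lceil4(a_0+1)/\delta\rceil$ times. For some large $\ell$ we obtain an $(\ell,-1)$-junction $\J$. Then \eqref{poly} gives
\[
\ell\le w(\J)\le\ell^{2\beta/M},
\]
which contradicts $M>2\beta$. Hence $N_c:=\|G_{z_c}\|$ is finite, and $G_{z_c}^4(o,o)\le N_c^4$.

For an integer $L\ge0$, let $G^{[L]}(x,y)$ be the part of $G_{z_c}(x,y)$ that comes from polymers with $\dist_A(x,y)\ge L$. Apply \eqref{cutpath} with $j=\lfloor L/(eN_c)\rfloor$. Since $\binom{L+1}{j}\ge(eN_c)^j$, we obtain
\begin{equation}\label{decay}
\|G^{[L]}\|\le N_c\,e^{-j}\le Ce^{-c_1L}
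\end{equation}
for some $c_1>0$. The exponential decay follows by taking $L=\dist(x,y)$, because $\dist_A\ge\dist$.
\end{proof}

\section{Critical exponents: proof of Theorem \ref{THM1}}\label{sec4}

By Theorem~\ref{THM2}, the quantity $\Lambda$ in \eqref{junction} is at most $N_c^2$. Recalling \eqref{deriv}, we therefore have
\begin{equation}\label{sharp}
\chi'\ge c\chi^3,\qquad\psi\ge c\chi^2\qquad\text{on }[z_c/2,z_c).
\end{equation}
Before using the second inequality, we compare intrinsic and ambient distances.

\begin{lemma}\label{ballistic}
There is $\eta>0$ such that $\eta(\psi-C)\le\chi\,\xi\le\psi$ for every $z<z_c$.
\end{lemma}

\begin{proof}
The upper bound follows from $\dist\le\dist_A$. For the lower bound, choose $\eta>0$ with $d^\eta\le e^{c_1/2}$. By \eqref{decay}, the segments $(A,o,y)$ such that $\dist(o,y)<\eta\dist_A(o,y)$ contribute to $\psi$ at most
\[
\sum_{L\ge1}L\,d^{\eta L+1}\,\|G^{[L]}\|\le C .
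\]
Every other segment contributes to $\chi\xi$ at least $\eta$ times its contribution to $\psi$.
\end{proof}

\begin{proof}[{\bf Proof of Theorem \ref{THM1}}]
Integrating the first inequality in \eqref{sharp} from $z$ to $z_c$, we obtain $\chi(z)\le C(z_c-z)^{-1/2}$. The matching lower bound is in \eqref{chibounds}.

Next, $\psi\le\chi^2$ by \eqref{cutpath} with $j=1$, so $\psi\asymp\chi^2$ by \eqref{sharp}. Since $\chi\to\infty$ as $z\uparrow z_c$, Lemma~\ref{ballistic} gives $\xi\asymp\chi$ near $z_c$. On the rest of $[z_c/2,z_c)$ the same relation holds by continuity and positivity. This proves \eqref{exps}.

Finally, put $s_j=t_j\lambda^{-j}$. Since $v(A)\asymp|A|+1$, the estimate for $\chi$ reads
\begin{equation}\label{laplace}
\sum_{j\ge0}(j+1)s_je^{-\tau j}\asymp\tau^{-1/2}\qquad\forall\tau\in(0,1/2].
\end{equation}
The choice $\tau=1/(2n)$ gives $\sum_{j\le n}(j+1)s_j\le C\sqrt n$, and a summation over dyadic blocks yields the upper bound in \eqref{tail}. For the lower bound, take $\tau=1/(Rn)$ with $R\ge2$. Since $(j+1)e^{-\tau j}\le2Rn$, from \eqref{laplace} we obtain
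\[
c\sqrt{Rn}\le C\sqrt n+2Rn\sum_{j>n}s_j ,
\]
with $c$ and $C$ independent of $R$. Fixing $R$ large enough completes the proof.
\end{proof}

\end{document}
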